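# Floating bodies of density different from 1/2, and counterexamples to the Barker–Larman problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge3$ we construct origin-symmetric convex bodies with analytic boundary, other than balls, that float in equilibrium in every orientation. Their densities fill a set of positive measure in every subinterval of $(0,1)$. The same construction answers the Barker–Larman problem negatively in every dimension $d\ge 3$. It also shows that a convex body whose floating body is a ball need not be a ball.

## 1. Introduction

A convex body $K\subset\mathbb R^d$ of density $\mathcal D\in(0,1)$ *floats in equilibrium in every orientation* if every hyperplane cutting off the volume $\mathcal D\operatorname{vol}K$ is orthogonal to the line joining the centroids of $K$ and of the part cut off. Ulam's Problem 19 in the Scottish Book asks whether $K$ must be a ball.

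In the plane there are counterexamples due to Auerbach [A] and Wegner [W1]. For $d\ge3$ and $\mathcal D=1/2$, Ryabogin [R] constructed convex counterexamples; see also Várkonyi [V]. At this density they cannot be centrally symmetric, by theorems of Schneider [Sc] and Falconer [F]. For $d\ge3$ and $\mathcal D\ne1/2$ no convex counterexample was known. Wegner [W2] found formal power series solutions in $\mathbb R^3$, assuming an unproved statement about common zeros of Legendre functions.

Barker and Larman [BL] asked whether a convex body containing a sphere in its interior is determined by the volumes of its sections by hyperplanes tangent to that sphere. Uniqueness is known for centred discs in the plane [Sa], among polytopes [Y], and for centred balls when the cap volumes are also prescribed [KO]. Haddad and Ryabogin [HR] proved it for certain balls among symmetric bodies of revolution in $\mathbb R^4$. Haddad [H] constructed a formal counterexample in $\mathbb R^4$ and left its convergence open.

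Let $\mathbb B$ be the unit ball. Let $\mathcal K$ be the class of origin-symmetric convex bodies of revolution that have real-analytic boundary of positive curvature and are **not** balls. In the next two theorems, $d\ge3$ and $U$ is any $C^\infty$-neighbourhood of $\mathbb B$.

**Theorem 1.** Every open interval in $(0,1)$ contains a set of positive Lebesgue measure of densities for which some $K\in\mathcal K\cap U$ floats in equilibrium in every orientation.

**Theorem 2.** Every open interval in $(0,1)$ contains a set of positive measure of radii $r$ for which some $K\in\mathcal K\cap U$ contains $r\mathbb B$ in its interior and satisfies
$$\operatorname{vol}_{d-1}(K\cap H)=\operatorname{vol}_{d-1}(\mathbb B\cap H)\quad\text{for every hyperplane $H$ tangent to }r\mathbb B .$$
The same statement holds with the volumes of the caps cut off by $H$ in place of the volumes of the sections. In that case $K$ and $\mathbb B$ have the same convex floating body $r\mathbb B$.

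The set of densities in Theorem 1 must depend on $U$:

**Theorem 3.** There is $s=s(d)$ such that, for almost every density, every convex body that floats in equilibrium in every orientation and is sufficiently $C^s$-close to $\mathbb B$ is a ball.

Our bodies bifurcate from the ball, and the main difficulty is small divisors. We parametrize the meridian of $K$ so that the endpoints of the relevant chords differ by a constant. The linearized operator then becomes exactly a weighted spherical cap transform, which we reduce to a diagonal operator modulo terms two orders lower.

The Newton scheme is that of Kolmogorov, Arnold and Moser, with the conjugacy as an unknown, as in [LM]. Order-by-order reduction is an idea from water wave theory [IPT]. Section 3 is a counterpart of the formal expansions in [W2] and [H].

## 2. The equations and the bifurcation points

Put $\chi_0=\delta_0$ (the Dirac mass), $\chi_j(x)=x_+^{j-1}/(j-1)!$ for $j\ge1$, and
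$$\Phi_j^K(\xi,p)=\int_K\chi_j(\mathbf x\cdot\xi-p)\,d\mathbf x,\qquad \xi\in\mathbb S^{d-1}.$$
Thus $\Phi_0$ is a section volume, $\Phi_1$ is a cap volume, and $\partial_p\Phi_{j+1}=-\Phi_j$. All hyperplanes below meet $\partial K$ transversally. Hence these integrals, and the analogous integrals over $\partial K$, depend smoothly on all smooth parameters.

Fix $m\in\{0,1,2\}$ and $t_0=\cos\theta_0$ with $0<\theta_0<\pi/2$. Let $\delta=\Phi_1^{\mathbb B}(\xi,t_0)$. For the body with radial function $1+u$, with $u$ small, define functions $p_u$ and $\mathcal F(u)$ on the sphere:

- if $m=0,1$, let $p_u\equiv t_0$ and $\mathcal F(u)=\Phi_m(\cdot,t_0)$;
- if $m=2$, let $\Phi_1(\xi,p_u(\xi))=\delta$ and $\mathcal F(u)=\Phi_2(\cdot,p_u)+\delta p_u$.

We shall solve $\mathcal F(u)=\text{const}$. For $m=0,1$ these are the problems of Theorem 2.

For $m=2$, let $g(\xi)$ be the integral of $\mathbf x$ over the cap of volume $\delta$ in direction $\xi$. Then $\mathcal F(u)(\xi)=g(\xi)\cdot\xi=\max_\eta g(\eta)\cdot\xi$, so the spherical gradient of $\mathcal F(u)$ is the tangential part of $g$. Therefore a body with centroid $0$ and density $\delta/\operatorname{vol}K$ floats in equilibrium in every orientation exactly when $\mathcal F(u)$ is constant.

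In all three cases
$$D\mathcal F(u)h\,(\xi)=\int_{\mathbb S^{d-1}}\chi_m\big((1+u)w\cdot\xi-p_u(\xi)\big)(1+u)^{d-1}h\,dw.\tag{1}$$

### Multipliers

Throughout,
$$\lambda=\tfrac{d-2}2,\qquad \nu=\lambda+m,\qquad \kappa=k+\lambda .$$
We identify zonal functions with even $2\pi$-periodic functions of the polar angle. Let $Y_k$ be the positive multiple of the Gegenbauer polynomial $C_k^\lambda(\cos x)$ that has norm one for the normalized inner product $\langle\cdot,\cdot\rangle$ on the sphere.

By the Funk–Hecke formula, the operator $R^j$ with kernel $\chi_j(w\cdot\xi-t)$ multiplies harmonics of degree $k$ by a number $\mu_k^j(t)$. We have $\mu_0^j>0$, $(\mu_k^{j+1})'=-\mu_k^j$, and
$$\mu_k^j(t)=c_j(1-t^2)^{\lambda+j-1/2}P_{k-j}^{\lambda+j}(t)\quad(k\ge j),\qquad P_n^a=C_n^a/C_n^a(1),$$
with $c_j>0$. The classical bound $\sin^a\theta\,|P_n^a(\cos\theta)|\le Cn^{-a}$ [Sz, §7.33] gives
$$|\mu_k^j(t)|\le C\kappa^{-\lambda-j}.\tag{2}$$
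This is uniform on $[-1,1]$ if $j\ge1$, and locally uniform on $(-1,1)$ if $j=0$. The Gegenbauer equation gives, for $k\ge m+2$,
$$(1-t^2)\mu_k^m-(2\nu+1)t\mu_k^{m+1}+\big(\kappa^2-(\nu+1)^2\big)\mu_k^{m+2}=0.\tag{3}$$

**Lemma 1.** Uniformly on compact subsets of $(0,\pi/2)$, for large $k$ we have $\mu_k^m(\cos\theta)=r_k(\theta)\sin\phi_k(\theta)$, where $|r_k|\asymp k^{-\nu}$, $r_k'=O(k^{-\nu})$, $\phi_k'=\kappa+O(1/k)$, and
$$\phi_k=\kappa\theta-\frac{(\nu+1)\pi}2+\frac{\nu(\nu-1)}{2\kappa}\cot\theta+O(k^{-2}).$$
The last error term vanishes if $\nu=1$.

*Proof.* The function $\psi=\sin^\nu\theta\,P^\nu_{k-m}(\cos\theta)$ solves $\psi''+(\kappa^2+V)\psi=0$ with $V=\nu(1-\nu)/\sin^2\theta$. Write $\psi=r\sin\phi$ and $\psi'=\kappa r\cos\phi$. Then $\phi'=\kappa+\kappa^{-1}V\sin^2\phi$ and $r'/r=O(1/k)$.

At $\pi/2$, parity gives $\phi\equiv(k-m+1)\pi/2 \pmod\pi$. The explicit values of $P_n^\nu$ and its derivative at $0$ give $|r|\asymp k^{-\nu}$. Now integrate from $\pi/2$, using $\int V\cos2\phi=O(1/k)$, which follows by integration by parts. ∎

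We record a consequence. Let $I$ be an interval in a fixed compact subset of $(0,\pi/2)$. Let $f$ be a real function on a subset of $I$, with $|f|\le C/k$ and $\operatorname{Lip}f\le C$. For large $k$ and small $\eta$,
$$\big|\{\theta:|\kappa^\nu\mu_k^m(\cos\theta)+f(\theta)|\le\eta\}\big|\le C'(|I|+1/k)\,\eta.\tag{4}$$
Indeed, this set lies in $O(1+k|I|)$ intervals on which $|\sin\phi_k|\le1/2$, and there $|\partial_\theta(\kappa^\nu\mu_k^m)|\ge ck$.

The kernel of $D\mathcal F(0)=R^m$ can be infinite-dimensional. The next lemma is our substitute for simplicity of the kernel.

**Lemma 2.** Every open interval in $(0,\pi/2)$ contains a point $\theta_0$ for which
$$S=\{k\text{ even}:\mu_k^m(\cos\theta_0)=0\}$$
is nonempty, $k_0=\min S$ is as large as we wish, and:

(a) distinct elements of $S$ differ by more than $k_0$;

(b) $\sin k\theta_0\ne0$ for even $k$ with $0<k\le k_0$.

*Proof.* Take $\theta_*=\pi n/(2q)$ in the interval, with $\gcd(n,q)=1$. Put $\varsigma=-1$ if $\nu=1/2$, and $\varsigma=1$ otherwise. Write $\theta=\theta_*+\varsigma\pi\eta/q$. By Lemma 1, for large even $k$ the equation $\mu_k^m(\cos\theta)=0$ reads
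$$\kappa\eta+\frac b\kappa+O(k^{-2})\in\varsigma\Big(\frac{q(\nu+1)-n\lambda}2-\frac{nk}2\Big)+q\mathbb Z,\qquad b=\frac{q|\nu(\nu-1)|\cot\theta}{2\pi}.$$
The right side is contained in $\beta_0+\mathbb Z$ for a fixed $\beta_0\in(0,1]$. It contains $\beta_0$ when $k/2$ lies in a suitable class mod $q$. For large $k_0$ of this kind, the intermediate value theorem gives a zero $\theta_0$ at which the left side equals $\beta_0$. In particular $\eta\sim\beta_0/k_0$.

As $k_0\to\infty$, we have $\theta_0\to\theta_*$ and $\theta_0\ne\theta_*$. Each $\mu_k^m$ has finitely many zeros, so $\min S\to\infty$. Hence the left side is positive for every $k\in S$: either $b/\kappa$ dominates the error, or $\nu=1$ and there is no error. It therefore equals $\beta_0+l$ with an integer $l\ge0$. Thus $\kappa\eta=\beta_0+l+o(1)$, and
$$\kappa=\frac{\beta_0+l}\eta-\frac b{\beta_0+l}+o(1),$$
uniformly in $k\in S$.

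So each $l$ gives at most one $k$, the value $l=0$ gives $k_0$, and raising $l$ raises $\kappa$ by at least $1/\eta-o(1)$. Also $1/\eta\ge k_0+\lambda-o(1)$. This proves $k_0=\min S$ and (a). For (b), note that $k\theta_0\in\frac\pi q(\mathbb Z+\varsigma k\eta)$ and $0<k\eta<1$. ∎

Fix such a $\theta_0$, with $k_0$ large. By Lemma 1,
$$\omega_k:=-t_0(\mu_k^m)'(t_0)\quad\text{satisfies}\quad|\omega_k|\asymp\kappa^{1-\nu}\qquad(k\in S).$$
A bar will denote the mean of a periodic function over its period. Put $\gamma_k=\langle Y_{k_0}Y_k,Y_k\rangle$ and $\gamma_\infty=\overline{Y_{k_0}}$.

**Lemma 3.** $\gamma_k\ge\frac34\gamma_{k_0}>0$ for $k_0\le k\le\infty$.

*Proof.* Let $j=k_0/2$. The mean of $C_{2j}^\lambda(\cos x)$ is $((\lambda)_j/j!)^2>0$. Dougall's linearization formula [AAR, §6.8], applied to the coefficient of $C_k^\lambda$ in $C_{2j}^\lambda C_k^\lambda$, gives
$$\frac{\gamma_k}{\gamma_\infty}=\prod_{i=1}^j\frac{\kappa^2-(i+\lambda-1)^2}{\kappa^2-i^2}.$$
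If $\lambda\ge1$, the factors are positive and nondecreasing in $k\ge k_0$. If $\lambda=1/2$, the product lies between $1$ and $\prod_i\frac{\kappa^2-(i-1)^2}{\kappa^2-i^2}=\frac{\kappa^2}{\kappa^2-j^2}\le\frac43$. ∎

## 3. A formal branch

In this section all multipliers are evaluated at $t_0$, and $N=60$. Let $\mathcal P$ be the algebra of finite linear combinations of the $Y_k$ with $k$ even. Polar coordinates and Funk–Hecke give
$$\langle\Phi_j(\cdot,p),Y_k\rangle=\Big\langle\int_p^{1+u}r^{d+j-2}\mu_k^j(p/r)\,dr,\;Y_k\Big\rangle.\tag{5}$$
So each Taylor term of $\Phi_j$ in $(u,p-t_0)$ is a multiplier applied to a power of $u$. Consequently, if $u=\sum_{n\ge1}\varepsilon^nu_n$ is a polynomial with $u_n\in\mathcal P$, then all Taylor coefficients in $\varepsilon$ of $p_u$ and $\mathcal F(u)$ lie in $\mathcal P$.

Let $\Sigma=\Phi_0^{\mathbb B}(\xi,t_0)$. The linear term of $p_u$ is $t_0\mathcal Nu$, where $\mathcal N$ is the multiplier with
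$$n_k=0\quad(m<2),\qquad n_k=\mu_k^1/(t_0\Sigma)\quad(m=2).$$
For $m=2$ we have $\omega_k=t_0^2\Sigma n_k$, and $n_0>1$ because a spherical cap has larger area than its base. By (2) we may assume $|n_{k_0}|<1$.

Let $\mathcal Q=D^2\mathcal F(0)$. Differentiating (5), and eliminating $p$ when $m=2$, gives
$$\langle\mathcal Q(u,v),Y_k\rangle=\omega_k\langle uv,Y_k\rangle-t_0^2\Sigma\,\langle\mathcal Nu\,\mathcal Nv,Y_k\rangle\qquad(k\in S).$$
Choose
$$u_1=Y_{k_0}+a,\qquad (1-n_0)a=-\tfrac12(1-n_{k_0})\gamma_{k_0}.$$
Then $a\ne0$, and
$$\langle\mathcal Q(u_1,u_1),Y_{k_0}\rangle=\omega_{k_0}\big[(1-n_{k_0})\gamma_{k_0}+2(1-n_0)a\big]=0 .$$
The other components of $\mathcal Q(u_1,u_1)$ with $k\in S$ vanish by Lemma 2(a). For the same reason, for $k,l\in S$,
$$\langle\mathcal Q(u_1,Y_l),Y_k\rangle=\ell_k\delta_{kl},\qquad \ell_k=\omega_k(1-n_{k_0})\big(\gamma_k-\tfrac12\gamma_{k_0}\big).\tag{6}$$
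Lemma 3 gives $|\ell_k|\ge c\kappa^{1-\nu}$.

**Solving to order $N$.** Choose $u_2\in\mathcal P$ with $R^mu_2=-\frac12\mathcal Q(u_1,u_1)$. Then $u=\varepsilon u_1+\varepsilon^2u_2$ satisfies, for $n=2$,
$$\mathcal F(u)=c(\varepsilon)+\varepsilon^{n+1}f+O(\varepsilon^{n+2}),\qquad c(\varepsilon)=\mathcal F(0)+\varepsilon a\mu_0^m,\quad f\in\mathcal P .$$
Suppose this holds for some $n\ge2$. By (6) there are $w\in\mathcal P\cap\ker R^m$ and $v\in\mathcal P$ with $\mathcal Q(u_1,w)+R^mv=-f$. Adding $\varepsilon^nw+\varepsilon^{n+1}v$ to $u$ raises $n$ by one. We obtain a polynomial $u=\varepsilon u_1+\cdots$ with $\mathcal F(u)=c(\varepsilon)+O(\varepsilon^N)$.

**Straightening the chords.** For $\pi$-periodic functions we shall use the equations
$$f(x)=A(x)+B(x+\theta)\qquad(A,B\text{ even},\ \bar B=0),\tag{7}$$
$$f(x)-\bar f=\zeta(x+\theta)-\beta(x)\qquad(\beta,\zeta\text{ odd}).\tag{8}$$
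At frequency $k>0$, each is a $2\times2$ system with determinant $\pm\sin k\theta$.

The incidence relation $(1+u(\varphi))\cos(\alpha-\varphi)=p_u(\alpha)$ has a branch
$$\alpha=T(\varphi)=\varphi+\theta_0+\varepsilon f_1(\varphi)+\cdots,\qquad f_1(x)=\cot\theta_0\,\big(u_1(x)-\mathcal Nu_1(x+\theta_0)\big).$$
The coefficients of this expansion are $\pi$-periodic trigonometric polynomials, and $\deg f_1\le k_0$. By Lemma 3,
$$\theta_1:=\bar f_1=\cot\theta_0\,(1-n_{k_0})\big(\gamma_\infty-\tfrac12\gamma_{k_0}\big)\ne0 .$$

Suppose $T(x)=x+\theta(\varepsilon)+\varepsilon^nf+O(\varepsilon^{n+1})$, where the mean of $f$ has been absorbed into $\theta(\varepsilon)=\theta_0+\theta_1\varepsilon+\cdots$. Solve (8) for $\varepsilon^nf$ with $\theta=\theta(\varepsilon)$. The solutions $\beta,\zeta$ are analytic in $\varepsilon$ and are $O(\varepsilon)$. For $n=1$ this follows from Lemma 2(b). For $n\ge2$ it holds because $\sin k\theta(\varepsilon)$ has at most a simple zero at $\varepsilon=0$. Hence
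$$(\mathrm{id}+\zeta)^{-1}\circ T\circ(\mathrm{id}+\beta)(x)=x+\theta(\varepsilon)+O(\varepsilon^{n+1}).$$
Iterating, we find odd diffeomorphisms $\varphi,\alpha=\mathrm{id}+O(\varepsilon)$, whose higher Taylor coefficients are $\pi$-periodic trigonometric polynomials, with
$$T(\varphi(x))=\alpha(x+\theta(\varepsilon))+O(\varepsilon^N).\tag{9}$$

Since $\theta_1\neq0$, we may use $\theta$ as the parameter. Let $z_0(\theta)$ be the Taylor polynomial of degree $N$ at $\theta_0$ of the triple $(\alpha,\,p_u\circ\alpha,\,c)$. **From now on $\varepsilon$ denotes a small fixed scale, and**
$$\theta\in I_\varepsilon=[\theta_0+\varepsilon,\theta_0+2\varepsilon].$$
Multipliers are now evaluated at $\cos\theta$.

## 4. Weighted cap transforms

### Function spaces

For periodic functions of one or two variables put
$$\|f\|_{\sigma,s}=\sum_n|\hat f_n|e^{\sigma|n|}(1+|n|)^s,$$
where $|n|$ is the $\ell^1$ norm. If $f$ also depends on $\varrho\in[-1,1]$, replace $|\hat f_n|$ by its $C^s$ norm in $\varrho$. These spaces are Banach algebras. For families depending on $\theta$, the norm $\|f\|^{\rm Lip}_{\sigma,s}$ is the supremum plus the Lipschitz constant in $\theta$. All constants below are uniform in $\sigma\in[1,4]$.

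Call a linear operation *regular* if it and its difference quotients in $\theta$ are bounded from $\|\cdot\|_{\sigma,s+l}$ to $\|\cdot\|_{\sigma,s}$, for a fixed $l$ and every $s$. Differentiation, translation by $\theta$, and restriction to $y=x+\theta$ or $\varrho=\cos\theta$ are regular. So is division by
$$\sin x,\qquad\sin y,\qquad\varrho-\cos\theta,\qquad\cos(x\pm y)-\cos\theta,$$
applied to functions vanishing on the corresponding zero set. For the trigonometric divisors, factor them into terms such as $e^{iy}-e^{i(x+\theta)}$, and use that $(a^n-b^n)/(a-b)$ is a sum of $|n|$ monomials.

On zonal functions we also use
$$\|v\|_{H^s}^2=\sum_ke^{2\sigma k}\kappa^{2s}|\langle v,Y_k\rangle|^2 .$$
The two scales of norms are equivalent up to a fixed shift of $s$. This is because $Y_k$ is a cosine polynomial of degree $k$ and size $O(\kappa^\lambda)$, orthogonal to all cosine polynomials of lower degree. An operator has *order $n$* if it is bounded $H^{s+n}\to H^s$ for the values of $s$ under consideration.

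Multiplication by $\cos ix$ has matrix entries bounded by $1$ and bandwidth $i$. Its norm on $H^s$ is therefore at most $Ce^{\sigma i}(1+i)^{|s|+1}$. The operator $\sin x\,\partial_x$ is tridiagonal with entries $O(\kappa)$. Hence $\beta\partial_x$ has order $1$ for odd $\beta$.

### The transforms

A *weight* is a function $W(x,y,\varrho)$ that is even and $2\pi$-periodic in each of $x,y$, and invariant under $(x,y)\mapsto(x+\pi,y+\pi)$. Its *trace* is $W^\sharp(x)=W(x,x+\theta,\cos\theta)$.

Write $w=(\cos x,\omega\sin x)$ and $\eta=(\cos y,\omega'\sin y)$ with $\omega,\omega'\in\mathbb S^{d-2}$. Put $r=\omega\cdot\omega'$, which has density proportional to $(1-r^2)^{\lambda-1}$, and
$$\varrho=w\cdot\eta=\cos x\cos y+r\sin x\sin y .$$
Define
$$R^j[W]v\,(y)=\int_{\mathbb S^{d-1}}\chi_j(\varrho-\cos\theta)\,W(x,y,\varrho)\,v(x)\,dw .$$
We consider these operators on $\pi$-periodic zonal functions, that is, on even degrees $k$.

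**Lemma 4.** (a) $R^j[W]$ has order $-\lambda-j$, with norm at most $C\|W\|_{\sigma,s+l}$ for a fixed $l$ and $s\ge0$. Its difference quotients in $\theta$ satisfy the same bound as operators of order $1$.

(b) If $W^\sharp=0$, then $R^j[W]=R^{j+1}[\widetilde W]$, where $W\mapsto\widetilde W$ is regular.

*Proof.* Put $t=\cos\theta$.

(a) Expanding $W$ in cosines of $x$ and $y$ reduces the claim to $W=f(\varrho)$. Then $R^j[W]$ is a multiplier. For $j=0$ it equals $f(t)\mu_k^0(t)$. For $j\ge1$, integration by parts shows that it equals
$$f(t)\mu_k^j(t)+\int_t^1\partial_\varrho^j\Big(f(\varrho)\frac{(\varrho-t)^{j-1}}{(j-1)!}\Big)\mu_k^j(\varrho)\,d\varrho .$$
Now apply (2). The $t$-derivatives of these multipliers are $O(\kappa)$.

(b) Let $\Gamma=\sin^2x\sin^2y-(\varrho-\cos x\cos y)^2$. At $\varrho=t$ it equals $(\cos(x-y)-t)(t-\cos(x+y))$. By evenness, $W(x,y,t)$ vanishes on all four lines $y=\pm x\pm\theta$. Dividing, we get
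$$W=\Gamma\,U_1(x,y)+(\varrho-t)\,U_2(x,y,\varrho).$$
On the sphere $\Gamma=(1-r^2)\sin^2x\sin^2y$. Integration by parts in $r$ gives
$$R^j[\Gamma U_1]=2\lambda R^{j+1}[(\varrho-\cos x\cos y)U_1],$$
with no boundary terms since $\lambda>0$. Finally, $R^j[(\varrho-t)U_2]=jR^{j+1}[U_2]$. ∎

### The nonlinear equation

Our unknown is $z=(\alpha,p,c)$. Here $\alpha-\mathrm{id}$ is odd, $p$ is even, both are $\pi$-periodic, and $c$ is a number. If $m<2$, we freeze $p\equiv t_0$. We work near $z_*=(\mathrm{id},t_0,\mathcal F(0))$.

Put $e(\alpha)=(\cos\alpha,\sin\alpha)$. Define a plane curve $X=(X_1,X_2)$ by
$$G(x,x\pm\theta)=0,\qquad\text{where } G(x,y)=X(x)\cdot e(\alpha(y))-p(y).\tag{10}$$
This is a linear system for $X(x)$ with determinant close to $\sin2\theta_0\neq0$. The function $X_1$ is even, $X_2$ is odd, and $X(x+\pi)=-X(x)$. At $(z_*,\theta_0)$ we have $X=e(x)$. So for real $z$ near $z_*$, the map $\mathbf X(w)=(X_1(x),X_2(x)\omega)$ parametrizes the boundary of an origin-symmetric convex body of revolution $K$.

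Let $\xi(y)=(\cos\alpha(y),\omega'\sin\alpha(y))$ and $\Phi_j(y)=\Phi_j^K(\xi(y),p(y))$. We must solve $F(z,\theta)=0$, where
$$F=F_1=\Phi_m-c\quad(m<2),\qquad F=(F_1,F_2)=(\Phi_2+\delta p-c,\ \Phi_1-\delta)\quad(m=2).$$
We also put
$$L_jv\,(y)=\int\chi_j\big(\mathbf X(w)\cdot\xi(y)-p(y)\big)v(x)\,dw .$$

Call a function-valued map of $(z,\theta)$ *regular* if for each $s$ there is $s'$ such that, for $\theta$ near $\theta_0$, it is bounded and holomorphic from a $\|\cdot\|_{\sigma,s'}$-ball about $z_*$ into the space with norm $\|\cdot\|_{\sigma,s}$, and uniformly Lipschitz in $\theta$. By Cauchy's estimates, its $z$-derivatives satisfy the same kind of bounds. The map $X$ is regular.

**Lemma 5.** We have $L_j=R^j[W_j]$, where $W_j$ is regular and equals $1$ at $(z_*,\theta_0)$. The maps $\Phi_j$ and $F$ are regular. Moreover,
$$W_m^\sharp(x)=\Big(\frac{X_2(x)}{\sin x}\cdot\frac{\sin\alpha(x+\theta)}{\sin(x+\theta)}\Big)^{-\lambda}\Big(\frac{G_x(x,x+\theta)}{\sin\theta}\Big)^{\nu-1}.\tag{11}$$

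*Proof.* By (10), $G=(\cos(x-y)-\cos\theta)/J$, where $J$ is regular and close to $1$. Put $J_\pm=J(\pm x,y)$. Since $J(-x,-y)=J(x,y)$, the functions $J_++J_-$ and $J_+J_-$ are even in each variable, and $J_+-J_-$ is odd in each variable.

In the integral defining $L_j$, write $\tilde r=\omega\cdot\omega'$. Then
$$\mathbf X\cdot\xi-p=\tfrac{1+\tilde r}2G(x,y)+\tfrac{1-\tilde r}2G(-x,y).$$
Substitute $1\pm\tilde r=(1\pm r)J_\pm/\Delta$, where
$$\Delta=\tfrac{1+r}2J_++\tfrac{1-r}2J_-=\frac{J_++J_-}2+\frac{J_+-J_-}{2\sin x\sin y}(\varrho-\cos x\cos y).$$
This gives
$$\mathbf X\cdot\xi-p=\frac{\varrho-\cos\theta}\Delta,\qquad(1-\tilde r^2)^{\lambda-1}d\tilde r=\Big(\frac{J_+J_-}{\Delta^2}\Big)^\lambda(1-r^2)^{\lambda-1}dr .$$
Hence $W_j=(J_+J_-)^\lambda\Delta^{1-j-2\lambda}$, which is a regular weight. On the trace we have $\Delta=J_+$, $1/J_+=G_x/\sin\theta$, and $1/J_-=X_2(x)\sin\alpha(y)/(\sin x\sin y)$. This proves (11).

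By the divergence theorem,
$$\Phi_j=\int\chi_{j+1}(\mathbf X\cdot\xi-p)\,\big(X_2'\cos\alpha-\tilde rX_1'\sin\alpha\big)\Big(\frac{X_2}{\sin x}\Big)^{2\lambda}dw .$$
Here $X_1'\sin\alpha$ is divisible by $\sin x\sin y$, and
$$2\Delta\,\tilde r\sin x\sin y=(J_+-J_-)\sin x\sin y+(J_++J_-)(\varrho-\cos x\cos y).$$
So the same substitution gives $\Phi_j=R^{j+1}[W]1$ for a regular weight $W$. Lemma 4(a) finishes the proof. ∎

By (9) and its reflection, the curve defined by $z_0(\theta)$ agrees with $(1+u(\varphi(x)))e(\varphi(x))$ up to $O(|\theta-\theta_0|^N)$. Thus $F(z_0(\theta),\theta)(y)$, which is smooth in real $(\theta,y)$, vanishes to order $N$ at $\theta_0$. By regularity with $\sigma=4$, its Fourier coefficients and their difference quotients on $I_\varepsilon$ are
$$O\big(\min(\varepsilon^{N-1},e^{-4|n|})\big)=O\big(\varepsilon^{(N-1)/4}e^{-3|n|}\big).$$
Therefore
$$\|F(z_0)\|^{\rm Lip}_{2,s}=O(\varepsilon^{13})\quad\text{for every }s.\tag{12}$$

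## 5. Inverting $L_m$

Let $\sigma\in[1,2]$. Consider a real family $z(\theta)$, defined on a subset of $I_\varepsilon$, with
$$\|z-z_0\|^{\rm Lip}_{\sigma,s_*}\le\varepsilon^2.\tag{H}$$
Proposition 6 and Lemma 7 below use finitely many operations, each losing a fixed number of derivatives. So only a bounded range of indices $s$ occurs. We fix that range and then take $s_*$ sufficiently large; all $O(\cdot)$ estimates refer to that range. Next we choose a large constant $M$, and finally a small $\varepsilon$.

Let $S_0$ be the finite set of $k\in S$ for which $|\partial_\theta\mu_k^m|<2M\kappa^{-\nu-1}$ at $\theta_0$. We impose the following conditions, for even $k$:
$$|\sin k\theta|\ge\varepsilon k^{-2}\qquad(k>0),\tag{D1}$$
$$|\mu_k^m|\ge M\varepsilon\kappa^{-\nu-1}\qquad(k\le\varepsilon^{-2},\ k\notin S_0).\tag{D2}$$

These conditions remove measure $o(\varepsilon)$ from $I_\varepsilon$. Indeed, for each fixed $k$ they hold on all of $I_\varepsilon$ once $\varepsilon$ is small. By (4), the indices $k>k_1$ remove at most
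$$C\sum_{k>k_1}\Big(\varepsilon+\frac1k\Big)\frac\varepsilon{k^2}+C\sum_{k_1<k\le\varepsilon^{-2}}\Big(\varepsilon+\frac1k\Big)\frac{M\varepsilon}k\le C'M\varepsilon\Big(\frac1{k_1}+\varepsilon\log\frac1\varepsilon\Big),$$
and $k_1$ can be taken arbitrarily large.

Under (D1), the solution operators of (7) and (8) have norm $O(\varepsilon^{-1})$ and Lipschitz constant $O(\varepsilon^{-2})$, with a fixed loss of derivatives.

**Proposition 6.** Under (H) and (D1) there is a real number $b=b(z,\theta)=O(\varepsilon)$, with Lipschitz constant $O(\varepsilon^{-2})$ in $(z,\theta)$, having the following property. Suppose that (D2) holds and that
$$|\mu_k^m+b\mu_k^{m+1}|\ge\kappa^{-\nu-3/2}\qquad(k>\varepsilon^{-2},\ k\text{ even}).\tag{D3}$$
Then $L_m$ has a right inverse $\mathcal G$ with norm $O(\varepsilon^{-1})$ and Lipschitz constant $O(\varepsilon^{-4})$ in $\theta$, with a fixed loss of derivatives.

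*Proof.* **Step 1: the leading term.** Solve (7) for $f=\log W_m^\sharp$. We claim that $A,B=O(\varepsilon)$.

The first factor in (11) contributes an even function of $x$ and an even function of $x+\theta$, both $O(\varepsilon)$. No division is needed for these. For the second factor, at $z=z_0$ and up to order $N$,
$$G_x(x,x+\theta)=(u\circ\varphi)'\cos(T\circ\varphi-\varphi)+(1+u\circ\varphi)\,\varphi'\sin(T\circ\varphi-\varphi).$$
Hence
$$\log\frac{G_x(x,x+\theta)}{\sin\theta}=(\theta-\theta_0)(g_1+g_2)+O(\varepsilon^2),$$
where $g_1=\partial_\theta\varphi'|_{\theta_0}$ is an even trigonometric polynomial and $\deg g_2\le k_0$. At $z_0$ the remainder estimate holds in our norms, since the left side is holomorphic in $(\theta,x)$ near $\{\theta_0\}\times\{|\operatorname{Im}x|\le5\}$. It persists under (H).

The term $g_1$ needs no division. The term $g_2$ meets no small divisor, by Lemma 2(b). The remainder contributes $O(\varepsilon)$, by (D1). This proves the claim.

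The weight $W_me^{-A(x)-B(y)}$ is $1+O(\varepsilon)$ and has trace $1$. By Lemma 4(b),
$$\mathcal L:=e^{-B}L_me^{-A}=R^m+E,\qquad E=R^{m+1}[V],\qquad V=O(\varepsilon).$$
Put $b=\overline{V^\sharp}$. The Lipschitz constants of $A,B,V,b$ in $(z,\theta)$ are $O(\varepsilon^{-2})$. With $\Lambda=\operatorname{diag}(\kappa^{\nu+1})$, Lemma 4(a) gives
$$\|\Lambda E\|_{H^s\to H^s}\le C_0\varepsilon,$$
where **$C_0$ does not depend on $M$**.

**Step 2: degrees up to $\varepsilon^{-2}$.** We first show that, for fixed $k,l\in S$,
$$\langle\mathcal LY_l,Y_k\rangle=\frac{\theta-\theta_0}{\theta_1}\,\ell_k\delta_{kl}+O(\varepsilon^2).\tag{13}$$
We have $\mathcal L=L_m-BR^m-R^mA+O(\varepsilon^2)$, and $\mu_k^m,\mu_l^m=O(\varepsilon)$. So we may replace $\mathcal L$ by $L_m$, and then $z$ by $z_0$.

By (1) and a change of variables, $L_m$ at $z_0$ agrees to order $N$ with $U_1D\mathcal F(u)U_2$. Here $U_1,U_2$ are weighted composition operators, smooth in $\theta$ and equal to the identity at $\theta_0$. Differentiate at $\theta_0$. The terms containing derivatives of $U_1,U_2$ drop out, because $D\mathcal F(0)$ is symmetric and annihilates $Y_k$ and $Y_l$. The remaining term is given by (6). This proves (13).

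Let $\Pi$ project onto degrees $k\le\varepsilon^{-2}$, and let $\Pi^\perp=I-\Pi$. Split $\varepsilon^{-1}\Lambda\Pi\mathcal L\Pi$ into blocks according to $S_0$ and its complement.

- By (13) and $|\ell_k|\ge c\kappa^{1-\nu}$, the $S_0$ block has an inverse of norm at most $C_1$ for small $\varepsilon$, with $C_1$ independent of $M$.
- The off-diagonal blocks have norm at most $C_0$.
- By (D2), the last block is a diagonal matrix with entries of modulus at least $M$, plus an operator of norm at most $C_0$.

Choose $M\ge2(C_0+C_0^2C_1)$. Then the Schur complement is boundedly invertible. Thus $\mathcal G_1=(\Pi\mathcal L\Pi)^{-1}\Pi$ has order $\nu+1$ and norm $O(\varepsilon^{-1})$. Moreover,
$$I-\mathcal L\mathcal G_1=\Pi^\perp(I-E\mathcal G_1)\tag{14}$$
has order $0$ and norm $O(1)$.

**Step 3: the next order.** Use (8) to find odd functions $\beta,\zeta=O(1)$ with
$$V^\sharp-b+\sin\theta\,\big(\zeta(x+\theta)-\beta(x)\big)=0 .$$
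Let $P=\operatorname{diag}(-\kappa^{-2}\sin^2\theta)$. By (2) and (3), $PR^m-R^{m+2}$ has order $-\nu-3$. Define
$$Z_1v=P\operatorname{div}(v\beta\partial_x),\qquad Z_2v=\zeta\partial_yPv,\qquad D=R^m+bR^{m+1},$$
where $\operatorname{div}(v\beta\partial_x)=(v\beta)'+2\lambda v\beta\cot x$ is the divergence on the sphere. The operators $Z_1,Z_2$ have order $-1$.

Integrate by parts in $R^mZ_1$, and differentiate under the integral in $Z_2R^m$. Modulo operators of order $-\nu-2$, this gives
$$\mathcal L(I+Z_1)-(I+Z_2)D\equiv R^{m+1}\big[V-b-\beta(x)\partial_x\varrho-\zeta(y)\partial_y\varrho\big].$$
The bracket is a weight, because
$$\sin x\,\partial_x\varrho=\varrho\cos x-\cos y,\qquad\sin y\,\partial_y\varrho=\varrho\cos y-\cos x .$$
On the trace, $\partial_x\varrho=\sin\theta=-\partial_y\varrho$, so the bracket has trace zero. By Lemma 4,
$$\mathcal L(I+Z_1)=(I+Z_2)D+E',\tag{15}$$
where $E'$ has order $-\nu-2$ and norm $O(1)$.

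**Step 4: the right inverse.** By (D3), $D^{-1}\Pi^\perp$ has order $\nu+3/2$ and norm at most $1$. Put
$$\mathcal G_2=\mathcal G_1+(I+Z_1)D^{-1}\Pi^\perp(I-E\mathcal G_1).$$
By (14) and (15),
$$\mathcal L\mathcal G_2=I+\mathcal E,\qquad\mathcal E=(Z_2+E'D^{-1})\Pi^\perp(I-E\mathcal G_1).$$
The operator $(Z_2+E'D^{-1})\Pi^\perp$ has order $-1/2$ and norm $O(1)$, and it acts only on degrees $k>\varepsilon^{-2}$. Hence $\|\mathcal E\|_{H^s\to H^s}=O(\varepsilon)$. So
$$\mathcal G=e^{-A}\mathcal G_2(I+\mathcal E)^{-1}e^{-B}$$
is a right inverse of $L_m$ with norm $O(\varepsilon^{-1})$.

For the Lipschitz bounds, use the product rule and the identity $T^{-1}-\tilde T^{-1}=T^{-1}(\tilde T-T)\tilde T^{-1}$, allowing a fixed loss of derivatives. This gives $O(\varepsilon^{-2})$ for $\mathcal L$ and $D^{-1}\Pi^\perp$, and $O(\varepsilon^{-4})$ for $\mathcal G_1$. It gives $O(\varepsilon^{-3})$ for $Z_1,Z_2,E',E\mathcal G_1$ and $\mathcal E$. Hence the Lipschitz constant of $\mathcal G$ is $O(\varepsilon^{-4})$. ∎

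## 6. Proof of Theorems 1 and 2

**Lemma 7 (Newton step).** Assume (H), (D1)–(D3), and $\mathfrak e:=\|F(z)\|^{\rm Lip}_{\sigma,s_*}\le\varepsilon^{12}$. Then there is a real correction $h$ with
$$\|h\|^{\rm Lip}_{\sigma,0}\le C\varepsilon^{-5}\mathfrak e,\qquad\|F(z+h)\|^{\rm Lip}_{\sigma,0}\le C\varepsilon^{-10}\mathfrak e^2 .$$

*Proof.* We treat $m=2$. For $m<2$, set every $\tau$ equal to zero and omit the equations containing $L_1v-\Phi_0\tau$.

Write a variation of $(z,\theta)$ in the form
$$\dot\alpha=\zeta\alpha',\qquad\dot p=\zeta p'+\tau,\qquad\dot X=\beta X'+v\mathbf n,\qquad\mathbf n=\frac{(X_2',-X_1')}{X'\cdot X'}\Big(\frac{\sin x}{X_2}\Big)^{2\lambda}.$$
Here $\beta,\zeta$ are odd and $v,\tau$ are even. The normalization makes $v\,dw$ equal to the normal velocity times the surface element. Thus $\dot\Phi_j=L_jv+\zeta\Phi_j'-\tau\Phi_{j-1}$, and
$$\dot F_1=L_mv-\dot c+\zeta F_1'-\tau F_2,\qquad\dot F_2=L_1v-\Phi_0\tau+\zeta F_2'.\tag{16}$$
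Differentiating (10), and using $G_y=-G_x$ on $y=x+\theta$, gives
$$\dot\theta+\zeta(x+\theta)-\beta(x)=\mathcal H(v,\tau):=\frac{v(x)\,\mathbf n(x)\cdot e(\alpha(x+\theta))-\tau(x+\theta)}{G_x(x,x+\theta)}.\tag{17}$$
Conversely, suppose that even functions $v,\tau$ satisfy $\overline{\mathcal H(v,\tau)}=0$. Then (8) gives $\beta,\zeta$ solving (17) with $\dot\theta=0$. By reflection, both linearized equations (10) hold. So these data come from a variation of $z$ at fixed $\theta$.

To arrange the mean value condition we use the formal branch. Let $(v_0,\tau_0,\dot c_0)=O(1)$ come from differentiating $z_0(\theta)$, so that $\dot\theta=1$. By (12), (16), (17) and (H), at the point $z$ we have
$$L_mv_0-\dot c_0=O(\varepsilon^2),\qquad L_1v_0-\Phi_0\tau_0=O(\varepsilon^2),\qquad\overline{\mathcal H(v_0,\tau_0)}=1+O(\varepsilon^2).$$
Put $v_*=v_0-\mathcal G(L_mv_0-\dot c_0)$ and $\tau_*=L_1v_*/\Phi_0$. Then $L_mv_*=\dot c_0$ and $\overline{\mathcal H(v_*,\tau_*)}=1+O(\varepsilon)$. The functions $v_*,\tau_*$ are $O(1)$, with Lipschitz constants $O(\varepsilon^{-2})$.

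Now set $v_1=-\mathcal GF_1$, $\tau_1=(L_1v_1+F_2)/\Phi_0$, and
$$(v,\tau,\dot c)=(v_1,\tau_1,0)-\frac{\overline{\mathcal H(v_1,\tau_1)}}{\overline{\mathcal H(v_*,\tau_*)}}\,(v_*,\tau_*,\dot c_0).$$
Then $\overline{\mathcal H(v,\tau)}=0$, and we obtain a variation $h=(\zeta\alpha',\,\zeta p'+\tau,\,\dot c)$. By Proposition 6 and (D1), the Lipschitz norms of $h,\zeta,\tau$ are $O(\varepsilon^{-5}\mathfrak e)$. We include in our range of indices the index $s'$ needed for regularity of $F$ with $s=0$.

By (16),
$$F+DF\,h=\zeta F'-(\tau F_2,0).$$
Taylor's formula and the regularity of $F$ give the quadratic estimate. ∎

### The iteration

Let $\sigma_n=1+2^{-n}$, and let $\Theta_{-1}\subset I_\varepsilon$ be the set where (D1) and (D2) hold. Suppose $z_n$ is defined on $\Theta_{n-1}$ and satisfies (H) with $\sigma=\sigma_n$. Put $b_n=b(z_n(\theta),\theta)$. Let $\Theta_n\subset\Theta_{n-1}$ be the compact set where
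$$|\mu_k^m+b_n\mu_k^{m+1}|\ge(1+2^{-n})\kappa^{-\nu-3/2}\quad\text{for all even }k>\varepsilon^{-2}.\tag{18}$$
On $\Theta_n$ define $z_{n+1}=z_n+h_n$ by Lemma 7.

Let $\mathfrak e_n=\|F(z_n)\|^{\rm Lip}_{\sigma_n,s_*}$. Since $\|f\|_{\sigma_{n+1},s_*}\le C2^{ns_*}\|f\|_{\sigma_n,0}$, we get
$$\mathfrak e_{n+1}\le C2^{ns_*}\varepsilon^{-10}\mathfrak e_n^2,\qquad\|h_n\|^{\rm Lip}_{\sigma_{n+1},s_*}\le C2^{ns_*}\varepsilon^{-5}\mathfrak e_n .$$
For small $\varepsilon$, induction starting from (12) gives
$$\mathfrak e_n\le\varepsilon^{12+n},\qquad\|h_n\|^{\rm Lip}_{\sigma_{n+1},s_*}\le\varepsilon^64^{-n}.$$
In particular (H) is preserved. On $\Theta=\bigcap_n\Theta_n$ the sequence converges to a family $z_\infty$ with
$$F(z_\infty(\theta),\theta)=0,\qquad\|z_\infty-z_0\|^{\rm Lip}_{1,s_*}\le2\varepsilon^6.\tag{19}$$

### The measure of $\Theta$

For $k>\varepsilon^{-2}$, the function $\kappa^\nu b_n\mu_k^{m+1}$ is $O(1/k)$ and has Lipschitz constant $O(1)$, uniformly in $n$. By (4), condition (18) for a single $k$ removes measure at most $C\varepsilon k^{-3/2}$. Hence $|\Theta_{-1}\setminus\Theta_0|\le C\varepsilon^2$.

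For $n\ge1$ we have $|b_n-b_{n-1}|\le C\varepsilon^44^{-n}$. By (2), a point of $\Theta_{n-1}$ can violate (18) only at indices with $k^{-1/2}\le C\varepsilon^42^{-n}$. Summing over these indices gives $|\Theta_{n-1}\setminus\Theta_n|\le C\varepsilon^52^{-n}$. Therefore
$$|\Theta|=(1-o(1))\,\varepsilon>0 .$$

### The bodies

For $\theta\in\Theta$, let $K_\theta$ be the body defined by $z_\infty(\theta)$. The functions $X_1$ and $X_2/\sin x$ are even and analytic in a fixed strip, so they are analytic functions of $\cos x$. Thus $\mathbf X$ is a real-analytic embedding, including at the poles. It tends to the identity in $C^\infty$ as $\varepsilon\to0$.

The radial function of $K_\theta$ is
$$1+\frac{\theta-\theta_0}{\theta_1}(Y_{k_0}+a)+O(\varepsilon^2),$$
which is not constant. So $K_\theta\in\mathcal K\cap U$ for small $\varepsilon$. Since $\alpha$ is a diffeomorphism, (19) says that $\mathcal F$ is constant for $K_\theta$.

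**Theorem 1 ($m=2$).** The body $K_\theta$ floats in equilibrium in every orientation at density $\delta/\operatorname{vol}K_\theta$. Volume is a regular function of $(z,\theta)$. Along $z_0$, its derivative at $\theta_0$ is $|\mathbb S^{d-1}|\,a/\theta_1\ne0$. By (19), the map $\theta\mapsto\delta/\operatorname{vol}K_\theta$ is therefore bi-Lipschitz on $\Theta$. Its image has positive measure and lies within $O(\varepsilon)$ of $\delta/\operatorname{vol}\mathbb B$.

By Lemma 2, the values $\delta/\operatorname{vol}\mathbb B$ are dense in $(0,1/2)$. Passing to complementary caps replaces $\mathcal D$ by $1-\mathcal D$ and covers $(1/2,1)$. ∎

**Theorem 2 ($m=0,1$).** We have $\Phi_m^{K_\theta}(\xi,t_0)=c_\infty(\theta)$ for all $\xi$. Along $z_0$, the derivative of $c$ at $\theta_0$ is $a\mu_0^m/\theta_1\ne0$. So $c_\infty$ is bi-Lipschitz on $\Theta$.

Let $\rho(\theta)=1+O(\varepsilon)$ be the radius of the centred ball with the same value of $\Phi_m(\cdot,t_0)$. Then $K=K_\theta/\rho(\theta)$ has the required property with $r=t_0/\rho(\theta)$, and $K\in U$ for small $\varepsilon$. These radii form a set of positive measure within $O(\varepsilon)$ of $t_0$. By Lemma 2, the available values $t_0$ are dense in $(0,1)$. ∎

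## 7. Proof of Theorem 3

It suffices to treat $\mathcal D<1/2$. Take $m=2$, and choose $\theta_0$ so that $\delta=\mathcal D\operatorname{vol}\mathbb B$. By (4) and the Borel–Cantelli lemma, for almost every $\mathcal D$ there is $c>0$ with
$$|\mu_k^2(t_0)|\ge c\kappa^{-\nu-2}\qquad\text{for all }k\ge2 .$$

Translate and rescale the floating body so that it has centroid $0$ and the volume of $\mathbb B$. Let $1+u$ be its radial function; no symmetry is assumed. By the normalization, the components of $u$ of degrees $0$ and $1$ are $O(\|u\|_{C^0}^2)$.

By transversality and Taylor's formula, for each $l$ there is $l'$ with
$$\|\mathcal F(u)-\mathcal F(0)-R^2u\|_{C^l}\le C\|u\|_{C^{l'}}^2 .$$
Take $l\ge\nu+2$. Since $\mathcal F(u)$ is constant, the lower bound on $\mu_k^2$ controls the components of degree at least $2$. Sobolev embedding and interpolation now give, for an integer $n=n(d)$,
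$$\|u\|_{L^2}\le C\|u\|_{W^{n,2}}^2\le C'\|u\|_{L^2}\|u\|_{W^{2n,2}} .$$
Hence $u=0$ if $\|u\|_{C^{2n}}$ is small. ∎
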